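\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\tP}{\widetilde{\mathbf{P}}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Bl}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1:}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Strong localization at all times]{Strong disorder implies strong localization at all times: optimal bounds for directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V_t$ be the mass of the most likely endpoint of the parabolic Anderson polymer on $\Z^d$. Carmona and Hu proved that strong disorder implies $\limsup V_t>0$. Under the same hypothesis we show that $1/V_t$ has an exponential moment bounded uniformly in time, and that almost surely $V_t\ge c/\log t$ for all large $t$. We also show that, in every dimension, both bounds are optimal up to the value of the constants.
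\end{abstract}

\maketitle

\section{Introduction}

Under $\PP$, let $\omega$ be the continuous time simple random walk on $\Z^d$ started at $0$, with total jump rate $\kappa>0$ and generator $L$. The \emph{environment} is a family $(B_x)_{x\in\Z^d}$ of independent standard Brownian motions, with law $\bP$ and filtration $(\G_t)$. For $\beta>0$ put
\[
H_t(\omega)=\int_0^t dB_{\omega(s)}(s),\qquad M_t^\omega=e^{\beta H_t(\omega)-\beta^2t/2},\qquad Z_t=\E[M_t^\omega].
\]
The \emph{polymer measure} is $\mu_t(d\omega)=Z_t^{-1}M_t^\omega\,\PP(d\omega)$. Its endpoint law, largest atom and overlap are
\[
\mu_t(x)=\mu_t(\omega(t)=x),\qquad V_t=\max_x\mu_t(x),\qquad I_t=\sum_x\mu_t(x)^2 .
\]

The martingale $Z_t$ has a limit which is either almost surely positive or almost surely zero (Bolthausen \cite{Bo}). The second case is called \emph{strong disorder}. It is equivalent to $\int_0^\infty I_t\,dt=\infty$ \cite{CH02,CSY,CH}. One speaks of \emph{very strong disorder} when the free energy $p=\lim t^{-1}\bE\log Z_t$ is negative. Carmona and Hu \cite{CH} proved that strong disorder implies \emph{strong localization}, that is, $\limsup_t V_t\ge c>0$ almost surely.

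Most later work concerns discrete time. Yoshida \cite{Y} extended the theorem of \cite{CH} to linear stochastic evolutions. Junk and Lacoin \cite{JL1,JL2} showed that strong and very strong disorder coincide, so that $V_t\ge c$ on a set of times of positive density; see \cite{HXX} for an adaptation of their argument to continuous space. Bates and Chatterjee \cite{BC}, after Vargas \cite{V}, proved that in very strong disorder the small atoms carry a small mass \emph{on average over time}. The overlap of whole paths is studied by Comets and Cranston \cite{CC} for the present model, and by Li, Sun, Wei and Zhang \cite{LSWZ} in the whole strong disorder phase of the discrete one. The endpoint law at a given large time has been described for exactly solvable models in dimension one \cite{CN,DZ}.

These results leave open how small $V_t$ can be, and how often. We determine the correct order for both questions.

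\begin{theorem}\label{main}
Let $d\ge1$ and assume strong disorder. There are constants $0<c<C<\infty$, depending only on $d,\kappa,\beta$, with the following properties.
\begin{enumerate}
\item[(i)] For every $\eps\in(0,1]$,
\[
e^{-C/\eps}\le \sup_{t\ge0}\bP(V_t\le\eps)\le Ce^{-c/\eps}.
\]
\item[(ii)] Almost surely,
\[
c\le\liminf_{t\to\infty}V_t\log t\le C\qquad\text{and}\qquad\limsup_{t\to\infty}V_t=1 .
\]
\end{enumerate}
\end{theorem}

The value of the $\limsup$ is an easy complement to the other statements. Since $I_t\ge V_t^2$, the bound $V_t\ge c/\log t$ fails in weak disorder, so the hypothesis cannot be weakened. The localization bounds come from an estimate on all the atoms. Let $\mu_t^*(1)\ge\mu_t^*(2)\ge\cdots$ be the masses $\mu_t(x)$ in decreasing order.

\begin{theorem}\label{ranked}
Assume strong disorder. There are $b>1$ and $C<\infty$ such that, for all $t>0$ and all integers $N\ge1$,
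\[
\bP\Big(\mu_t^*(j)\le C\,(N/j)^b\,\mu_t^*(N)\ \text{ for all } j\ge N\Big)\ge1-e^{-N}.
\]
\end{theorem}

If $1/b<\theta<1$, then $\sum_x\mu_t(x)^\theta\le C_\theta N^{1-\theta}$ on this event. Hence
\[
\sup_t\bE\sum_x\mu_t(x)^\theta<\infty,\qquad
\sup_t\bE\sum_x\mu_t(x)\one_{(\mu_t(x)\le\eps)}\le C_\theta\,\eps^{1-\theta}.
\]
For this model, the pure atomicity of \cite{BC} therefore holds at every time and with a polynomial rate. We do not identify the best constants in Theorem \ref{main}, and our proofs use the Gaussian nature of the environment.

The paper is organized as follows. Section 2 shows that, in strong disorder, raising $\log Z_T$ by an amount $u$ of order $T$ costs a probability larger than $e^{-u/b}$, with $b>1$, as long as $u/T$ is small. In Section 3 we deduce that a bound on the ranked masses at one time yields a much better bound at a later time. Section 4 constructs environments of probability $e^{-CN}$ in which $N$ sites have mass comparable to the maximum. The theorems are proved in Section 5. The standard Gaussian facts (G1)--(G4) that we use are stated in the appendix.

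\section{The partition function}

Constants $c,C$ may change from line to line. We write $|x|$ for the sup norm, $\Box(x,r)$ for the closed ball, and $\pi_t(x)=\PP(\omega(t)=x)$. Let
\[
Z_t(x,y)=\E_x[M_t^\omega;\,\omega(t)=y],\qquad Z_t(y)=Z_t(0,y),\qquad f_t(y)=\sum_xf(x)Z_t(x,y),
\]
where $f\ge0$ is a summable initial condition. The \emph{weight} of a set of paths is the integral of $M_t^\omega$ over this set with respect to $\sum_xf(x)\PP_x$. By default $f=\one_{\{0\}}$.

We shall often use three elementary bounds. The number $\nu$ of jumps in $[0,t]$ is Poisson, so
\begin{equation}\label{jumps}
\PP(\nu\ge k)\le\E[e^\nu;\nu\ge k]\le e^{Ct-k}.
\end{equation}
Keeping only the paths that do not move during $[s,t]$ gives
\begin{equation}\label{stay}
f_t(z)\ge f_s(z)\exp\big(\beta(B_z(t)-B_z(s))-C(t-s)\big).
\end{equation}
By Jensen's inequality, there is a centered Gaussian variable $\mathcal N$ with variance in $(0,t]$ such that
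\begin{equation}\label{jensen}
\log Z_t(y)\ge\log\pi_t(y)-\beta^2t/2+\beta\mathcal N .
\end{equation}

Let $0<\theta\le1$. By Jensen's inequality $\bE Z_t^\theta$ is supermultiplicative and $\bE\log Z_t$ is superadditive. Thus $\bE\log Z_t\le pt$, the limit $\psi(\theta)=\lim(\theta t)^{-1}\log\bE Z_t^\theta$ exists, and
\begin{equation}\label{sandwich}
\bE Z_t^\theta\le e^{\theta t\psi(\theta)}\le\sum_y\bE Z_t(y)^\theta .
\end{equation}
The second inequality is the bound of Comets and Vargas \cite{CV}: decompose $Z_{nt}$ at the times $t,2t,\dots$ and use $(\sum a_i)^\theta\le\sum a_i^\theta$.

The function $\psi$ is nondecreasing, and it is convex by (G4). Jensen's inequality and (G1) give
\begin{equation}\label{psi}
-(1-\theta)\beta^2/2\le\psi(\theta)\le0,\qquad p\le\psi(\theta)\le p+\theta\beta^2/2 .
\end{equation}
For $t$ large and $1/t\le\theta\le1$, \eqref{jumps} yields
\begin{equation}\label{tail}
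\sum_{|y|>t^2}\bE Z_t(y)^\theta\le\sum_{|y|>t^2}e^{\theta(Ct-|y|)}\le e^{-\theta t^2/2},
\end{equation}
and therefore, by \eqref{sandwich},
\begin{equation}\label{maxmom}
\bE Z_t^\theta\ge\bE\max_yZ_t(y)^\theta\ge t^{-C}e^{\theta t\psi(\theta)}.
\end{equation}
Taking $\theta=t^{-1/2}$ and using (G1), we get
\begin{equation}\label{rate}
\bE|\log Z_t-pt|\le C\sqrt t\log t .
\end{equation}

The next proposition is the Junk--Lacoin theorem for our model; it was conjectured in \cite{CH}. As \cite{JL1,JL2} treat discrete time, we include a proof. It follows their strategy, and its first step is a variant of the argument of \cite{CH}.

\begin{proposition}\label{vsd}
Strong disorder implies $\psi(1/2)<0$, and hence $p<0$.
\end{proposition}

\begin{proof}
We use size biasing, as in \cite{Bi}. Under $\tP$, take a random walk $\zeta$ and add the drift $\beta\one_{(\zeta(s)=x)}$ to $B_x$. Then $d\tP=Z_t\,d\bP$ on $\G_t$. The positive $\tP$-martingale $1/Z_t$ converges, and $\tP(Z_t\le a)=\bE[Z_t;Z_t\le a]\to0$ for each $a$. So $Z_t\to\infty$ $\tP$-a.s. By Girsanov's theorem, the processes $\widetilde B_x=B_x-\beta\int\mu_s(x)ds$ are independent $\tP$-Brownian motions. Moreover $\log Z_t$ is a $\tP$-martingale with bracket $\beta^2\int_0^tI_s\,ds$, plus half of this bracket. Hence $\int_0^\infty I_s\,ds=\infty$ $\tP$-a.s.

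Let $G_\infty=\int_0^\infty\pi_{2s}(0)\,ds$. We check that $\beta^2G_\infty>1$. This is clear if $d\le2$. For $d\ge3$, Birkner and Sun (\cite[Theorem 1.3]{BS1} for $d\ge4$, \cite[Theorem 1.2]{BS2} for $d=3$) proved that there is $a>1/G_\infty$ such that
\[
\E\exp\Big(a\int_0^\infty\one_{(\omega(s)=\zeta(s))}ds\Big)<\infty\quad\text{for almost every }\zeta.
\]
Since $\tE[Z_t\mid\zeta]=\E\exp(\beta^2\int_0^t\one_{(\omega(s)=\zeta(s))}ds)$ and $Z_t\to\infty$, Fatou's lemma forces $\beta^2>a$.

\claim1 $\limsup V_t>0$ $\tP$-a.s.

Choose $\lambda>0$ so that $G=\int_0^\infty e^{-\lambda s}\pi_{2s}\,ds$ satisfies $\beta^2G(0)>1$. We have $2LG=\lambda G-\one_{\{0\}}$ and $\sum G=1/\lambda$. The parabolic Anderson equation $dZ_t(x)=LZ_t(x)dt+\beta Z_t(x)dB_x$ gives
\[
d\mu_t(x)=L\mu_t(x)\,dt+\beta\mu_t(x)\Big(d\widetilde B_x-\sum_y\mu_t(y)\,d\widetilde B_y\Big).
\]
The bounded process $X_t=\sum_{x,y}G(x-y)\mu_t(x)\mu_t(y)$ therefore has drift
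\begin{multline*}
\lambda X_t-I_t+\beta^2\sum_{x,y}G(x-y)\mu_t(x)\mu_t(y)\big(\one_{(x=y)}-\mu_t(x)-\mu_t(y)+I_t\big)\\
\ge\big(\beta^2G(0)-1-2\beta^2V_t/\lambda\big)I_t .
\end{multline*}
Its martingale part has bracket at most $C\int_0^tI_s\,ds$, so it is $o(\int_0^tI_s\,ds)$. On $\{V_t\to0\}$ we would get $X_t\to\infty$, which is impossible.

\claim2 let $\eps=1/(100d)$. There is $S$ such that $\tE Z_{kS}^\eps\ge2^k$ for all $k\ge1$.

By Claim 1, $\sigma=\inf\{t:Z_t^\eps V_t^{1+\eps}\ge4\}$ is finite $\tP$-a.s. For $S$ large,
\[
\bE\big[(Z_\sigma V_\sigma)^{1+\eps};\sigma\le S\big]\ge4\tP(\sigma\le S)\ge2 .
\]
Restart the polymer from its favorite site at time $\sigma$, and repeat this $k$ times. By the strong Markov property and optional stopping for the submartingale $Z^{1+\eps}$, we get $\bE Z_{kS}^{1+\eps}\ge2^k$. This is the claim.

\medskip
Take $k$ large and $s=kS$. There is $u\ge2^k$ with $\tP(Z_s\ge u)\ge u^{-2\eps}$, since otherwise $\tE Z_s^\eps\le2^{k\eps}+1$. Let $n=\lceil u^{3\eps}\rceil$ and $t=ns\le u^{4\eps}$. Let $A$ be the event that, for some $0\le i<n$ and $|x|\le t^2$, the partition function of duration $s$ started from $x$ at time $is$ is at least $u$. Markov's inequality gives $\bP(A)\le n(2t^2+1)^d/u$. Under $\tP$, the partition functions started from the points $(is,\zeta(is))$ are independent copies of $Z_s$. So $\tP(A^c)\le(1-u^{-2\eps})^n+e^{Ct-t^2}$. It follows that
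\[
\bE[Z_t\wedge1]\le\bP(A)+\tP(A^c)\le u^{-1/2}.
\]
Since $Z_t=(Z_t\wedge1)(Z_t\vee1)$, the Cauchy--Schwarz inequality gives $\bE Z_t^{1/2}\le2u^{-1/4}$. By \eqref{tail}, $\sum_y\bE Z_t(y)^{1/2}\le Cu^{8d\eps-1/4}+e^{-t^2/4}<1$, and \eqref{sandwich} concludes the proof.
\end{proof}

From now on we assume strong disorder. Let $\psi'$ denote the right derivative. Since $\psi(1/2)<0=\psi(1-)$, we can fix $0<\theta_0<\theta_1<1$ with $\psi'(\theta_0)>0$. Put $b_-=1/\theta_1$ and $b_+=1/\theta_0$, so that $1<b_-<b_+$.

To a large integer $T$ we attach
\[
R=T^2,\qquad D=(4R+1)^d,\qquad\eta=T^{4/5},\qquad Q(g)=\inf_{0<\theta\le1}\big(T\psi(\theta)+g/\theta\big)\quad(g\ge0).
\]
Let $Z_t^\circ(x,y)$ be the part of $Z_t(x,y)$ coming from paths that stay in $\Box(x,2R)$. We split $\Z^d$ into its $D$ \emph{classes} modulo $4R+1$. Sites of the same class have disjoint boxes $\Box(x,2R)$.

For $b=1/\theta\in[b_-,b_+]$ let $g_b=T\theta^2\psi'(\theta)$. By convexity, the infimum defining $Q(g_b)$ is attained at $\theta$. Thus
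\begin{equation}\label{gb}
\begin{gathered}
\text{the concave function } g\mapsto Q(g)-bg\text{ is maximal at }g_b,\\
0\le g_b\le CT,\qquad g_b-g_{b'}\ge c(b'-b)T\quad\text{for }b_-\le b<b'\le b_+ .
\end{gathered}
\end{equation}
The function $Q$ describes the upper quantiles of $\log Z_T$.

\begin{proposition}\label{quant}
For all $g\ge0$ we have $\bP(\log Z_T>Q(g))\le e^{-g}$. If $T$ is a large perfect square and $0\le g\le g_{b_-}$, then
\[
\bP\Big(\max_y\log Z_T^\circ(0,y)\ge Q(g)-\eta\Big)\ge e^{-g-\eta}.
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{sandwich} and Markov's inequality. For the second, let $T=m^2$ and
\[
\xi=\log\max_yZ_m(y),\qquad\Lambda(\theta)=\log\bE e^{\theta\xi},\qquad\Xi(\theta)=\theta\Lambda'(\theta)-\Lambda(\theta).
\]
We have $\bE e^{2\xi}\le\bE Z_m^2\le e^{Cm}$ and, by \eqref{jensen}, $\bE e^{-\xi}\le e^{Cm}$. So for $\theta\in[0,1]$ the variable $e^{|\xi|}$ has mean at most $e^{Cm}$ under the law tilted by $e^{\theta\xi}$. Hence $\Lambda''(\theta)\le Cm^2$ and $\Xi(\theta)\le Cm^2\theta^2$. On the other hand, by \eqref{sandwich}, \eqref{maxmom} and the convexity of $\psi$,
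\[
\Xi(1)\ge\Lambda'(1)\ge\frac{\Lambda(1)-\Lambda(\theta_1)}{1-\theta_1}\ge m\theta_1\psi'(\theta_1)-C\log m ,
\]
while $g/m\le m\theta_1^2\psi'(\theta_1)$. There is therefore $\theta\in[1/m,1]$ with $\Xi(\theta)=g/m+\sqrt m$. By \eqref{maxmom},
\[
m\Lambda'(\theta)=m(\Lambda(\theta)+\Xi(\theta))/\theta\ge T\psi(\theta)+g/\theta\ge Q(g).
\]

Restarting from the best endpoint after each time interval of length $m$ shows that $\log Z_T$ is at least a sum of $m$ independent copies of $\xi$. Under the tilted law, this sum is within $Cm^{3/2}$ of $m\Lambda'(\theta)$ with probability at least $1/2$. Removing the tilt gives
\[
\bP\big(\log Z_T\ge Q(g)-CT^{3/4}\big)\ge\tfrac12e^{-m\Xi(\theta)-Cm^{3/2}}\ge e^{-g-CT^{3/4}}.
\]
By \eqref{jumps}, the paths leaving $\Box(0,2R)$ have weight larger than $e^{-R}$ with probability at most $e^{CT-R}$. They can be discarded because $Q(g)\ge pT$ and $g\le CT$. Selecting the best endpoint costs a factor $D$.
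\end{proof}

\section{The ranked masses of the polymer measure}

The walk can travel arbitrarily far in a bounded time. Since we need error probabilities $e^{-n}$ with $n$ much larger than $T$, the bound \eqref{jumps} is not enough to discard long trips. We show instead that long trips can produce many heavy sites only if there are also many much heavier sites.

Let $0<t\le T$. Write $f_t(y)=f_t^{\rm near}(y)+f_t^{\rm far}(y)$, where the second term is the weight of the paths that end at $y$ and have visited the sphere $S_y=\{z:|z-y|=R\}$. Then
\begin{equation}\label{near}
f_t^{\rm near}(y)\le\sum_{|x-y|<R}f(x)Z_t^\circ(x,y).
\end{equation}
Put $\Sigma(f,v)=\sum_z\min(1,e^{-v}f(z))$.

\begin{lemma}\label{far}
Let $T$ be large, $0<t\le T$, $v\in\mathbb R$ and $n\ge1$. For every summable $f\ge0$, with probability at least $1-3e^{-n}$,
\[
\#\{y:f_t^{\rm far}(y)\ge e^v\}\le CD\big(\Sigma(f_t,v+R/2)+n\big).
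\]
\end{lemma}

\begin{proof}
Let $\hat f(z)=\sup_{s\le t}f_s(z)$. Doob's $L^2$ inequality for the submartingale $e^{\kappa s}f_s(z)$ and Minkowski's inequality give $\bE\hat f(z)\le C_t\,(f*\pi_t)(z)$. So $\sum\hat f<\infty$ a.s. This justifies passing from finite to infinite products below, by Fatou's lemma.

\claim1 with probability at least $1-e^{-n}$,
\[
\#\{y:f_t^{\rm far}(y)\ge e^v\}\le4D\,\Sigma(\hat f,v+3R/4)+2Dn.
\]

Fix $y$. For $|x-y|<R$, let $F_s(x)$ be the weight at time $s$ of the paths that are at $x$ and have visited $S_y$. Then $F$ solves the parabolic Anderson equation inside $S_y$, with initial value $0$ and boundary values $f_s(z)$. Let $\pi^y$ be the kernel of the walk killed on $S_y$, and set
\[
X_y(s)=e^{-v}\sum_xF_s(x)\,\pi^y_{t-s}(x,y).
\]
We have $X_y(0)=0$ and $X_y(t)=e^{-v}f_t^{\rm far}(y)$. By It\^o's formula, $X_y$ is the sum of a stochastic integral against $(B_x)_{|x-y|<R}$ and of the increasing process
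\[
A_y(s)=e^{-v}\frac{\kappa}{2d}\int_0^s\sum_{z\in S_y}\ \sum_{x\sim z,\,|x-y|<R}f_r(z)\,\pi^y_{t-r}(x,y)\,dr .
\]
By \eqref{jumps}, $A_y(t)\le e^{-v-3R/4}\sum_{z\in S_y}\hat f(z)$. Hence $\sum_y\min(1,A_y(t))\le D\,\Sigma(\hat f,v+3R/4)$.

The process $(1+X_y)e^{-A_y}$, stopped when $X_y$ or $A_y$ reaches $1$, is a bounded supermartingale started at $1$. Its final value is at least $e^{U_y}$, where
\[
U_y=\tfrac12\one_{(X_y(t)\ge1)}-2\min(1,A_y(t)).
\]
For the sites $y$ of one class these supermartingales have zero mutual brackets, so their product is a supermartingale. H\"older's inequality over the classes gives $\bE\exp(D^{-1}\sum_yU_y)\le1$, and Markov's inequality proves the claim.

\claim2 for $w\in\mathbb R$ and $n'\ge1$, with probability at least $1-e^{-n'}$,
\[
\#\{\hat f\ge e^w\}\le2\,\#\{f_t\ge e^{w-CT}\}+2n'.
\]

Let $\tau_z=\inf\{s:f_s(z)\ge e^w\}$. Say that $z$ fails if $\tau_z\le t$ and $B_z(t)-B_z(\tau_z)<-T$. Let $\phi_z=\one_{(z\text{ fails})}-\frac12\one_{(\tau_z\le t)}$. Given $\G_{\tau_z\wedge t}$, failure has probability at most $1/4$, so $\bE[e^{\phi_z}\mid\G_{\tau_z\wedge t}]\le1$. The bounded variable $e^{\phi_z}/\bE[e^{\phi_z}\mid\G_{\tau_z\wedge t}]$ equals $1$ plus a stochastic integral against $B_z$ alone. The corresponding martingales are orthogonal, so $\bE\exp(\sum_z\phi_z)\le1$. Thus $\sum_z\phi_z\le n'$ with probability at least $1-e^{-n'}$. By \eqref{stay}, a site with $\tau_z\le t$ that does not fail has $f_t(z)\ge e^{w-CT}$. This proves the claim.

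\medskip
For any $F\ge0$, the quantities $\Sigma(F,w)$ and $\sum_{k\ge0}e^{-k}\#\{F\ge e^{w-k}\}$ agree up to an absolute constant factor. Apply Claim 2 with $w=v+3R/4-k$ and $n'=n+k$, for all $k\ge0$. With probability at least $1-2e^{-n}$ we get $\Sigma(\hat f,v+3R/4)\le C(\Sigma(f_t,v+R/2)+n)$. Together with Claim 1 this proves the lemma.
\end{proof}

For $u\ge1$ let $f^*(u)$ be the $\lceil u\rceil$-th largest value of $f$, and let $h_f(r)=\log f^*(e^r)$. We call $f$ \emph{$(r,b,\ell)$-steep} if
\[
h_f(r+s)\le h_f(r)-bs+\ell\qquad\text{for all }s\ge0 .
\]
This property is unchanged when $f$ is multiplied by a constant. The next proposition is the main step of the paper. It says that the evolution reduces both the rank $e^r$ and the error $\ell$, at a small cost in $b$.

\begin{proposition}\label{step}
Let $T$ be a large perfect square, $\delta=T^{-1/20}$, $r\ge0$ and $b_-\le b\le b_+-2\delta$. Assume one of the following:
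\begin{enumerate}
\item[(a)] $t=T$, and $f$ is positive, summable and $(r+3\eta+g_{b+\delta},\,b+2\delta,\,T^{5/6})$-steep;
\item[(b)] $0<t\le T$ and $f=\one_{\{0\}}$.
\end{enumerate}
Then $f_t$ is $(r,b,C_1\eta)$-steep with probability at least $1-2\exp(-e^{r+\eta})$, where $C_1=4b_++3$. How large $T$ must be does not depend on $r,b,t,f$.
\end{proposition}

\begin{proof}
Put $r_0=r+3\eta$, $g_0=g_{b+\delta}$ and $g_1=g_b$. By \eqref{gb}, $\delta(g_1-g_0)\ge cT^{9/10}\ge T^{5/6}$. The two claims below concern case (a), in which we set
\[
U=\sup_{0\le g\le g_1}\big(h_f(r_0+g)+Q(g)\big).
\]

\claim1 $h_{f_T}(r)\ge U-2\eta$ with probability at least $1-\exp(-e^{r+\eta})$.

Choose $g\in[0,g_1]$ attaining the supremum up to $\eta$. Some class contains at least $e^{r_0+g}/D$ sites $x$ with $\log f(x)\ge h_f(r_0+g)$. By Proposition \ref{quant}, each of them independently has probability at least $e^{-g-\eta}$ of producing a site $y\in\Box(x,2R)$ with $f(x)Z_T^\circ(x,y)\ge e^{U-2\eta}$. These sites $y$ are distinct, and their expected number is at least $e^{r+2\eta}/D\ge8e^{r+\eta}$. The claim follows from Chernoff's bound.

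\claim2 let $s\ge0$ and $n=e^{r_0+s}$. With probability at least $1-e^{-n}$,
\[
\#\{y:f_T^{\rm near}(y)>De^{U-bs}\}\le CD^2n .
\]

For $g\ge0$ let $\tilde g=g+\frac{\delta}{b_+}(g-g_1)_+$. We first show that
\begin{equation}\label{key}
h_f(r_0+s+g)+Q(\tilde g)\le U-bs .
\end{equation}
If $s+g\le g_1$, then $\tilde g=g$ and $Q(g)\le Q(s+g)-bs$ by \eqref{gb}. So \eqref{key} follows from the definition of $U$. If $s+g>g_1$, steepness and \eqref{gb} give
\begin{align*}
h_f(r_0+s+g)&\le h_f(r_0+g_0)-(b+2\delta)(s+g-g_0)+\delta(g_1-g_0),\\
Q(\tilde g)&\le Q(g_0)+(b+\delta)(g-g_0)+\delta(g-g_1)_+ .
\end{align*}
The sum of the right-hand sides is at most $U-bs-\delta(s+g-g_1)+\delta(g-g_1)_+$, which proves \eqref{key}.

Let $E_x=\{f(x)\sum_yZ_T^\circ(x,y)>e^{U-bs}\}$. If $x$ has rank $ne^g$ for $f$, with $g\ge0$, then $\bP(E_x)\le e^{-\tilde g}$ by \eqref{key} and Proposition \ref{quant}. Hence
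\[
\sum_x\bP(E_x)\le n+1+n\int_0^\infty e^{g-\tilde g}dg=n+1+n(g_1+b_+/\delta)\le CTn .
\]
The events $E_x$ are independent within a class. H\"older's inequality gives
\[
\bE\exp\Big(D^{-1}\sum_x\one_{E_x}\Big)\le\exp\Big(2D^{-1}\sum_x\bP(E_x)\Big).
\]
So at most $CDn$ of them occur, with probability at least $1-e^{-n}$. By \eqref{near}, every $y$ counted in the claim is within distance $R$ of a site $x$ for which $E_x$ occurs. The claim follows.

\medskip
We now define a good event. For each integer $j>e^{r+4\eta}$ put $n=je^{-\eta}$, and write $n=e^{r_0+s}$ with $s>0$. By (G1), with probability at least $1-2e^{-n}$ the integer
\[
v_j=\lfloor\log f_t^*(j)\rfloor-1
\]
belongs to a deterministic set of at most $C\sqrt{Tn}$ values. We require this, together with the conclusion of Lemma \ref{far} for each of these values. In case (a) we also require the conclusions of Claim 2 for each $j$, and of Claim 1. The total probability of failure is at most
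\[
\exp(-e^{r+\eta})+\sum_{j>e^{r+4\eta}}C\sqrt{Tje^{-\eta}}\,\exp(-je^{-\eta})\le2\exp(-e^{r+\eta}).
\]

Since $\sum f^{1/b}<\infty$, we have $\bE\sum f_t^{1/b}<\infty$, and so $j^bf_t^*(j)\to0$ a.s. Let $j$ maximize $j^bf_t^*(j)$ over the integers $j\ge e^r$. It suffices to prove that, on the good event,
\begin{equation}\label{goal}
\log\big(j^bf_t^*(j)\big)\le br+h_{f_t}(r)+C_1\eta .
\end{equation}
This is obvious if $j\le e^{r+4\eta}$. Otherwise, let $n$, $s$ and $v=v_j$ be as above. By maximality, $f_t^*(i)\le(j/i)^be^{v+2}$ for $i>n$. Therefore
\[
\Sigma(f_t,v+R/2)\le n+e^{2-R/2}\sum_{i>n}(j/i)^b\le2n .
\]
By Lemma \ref{far}, at most $CDn<j/2$ sites have $f_t^{\rm far}\ge e^v$. But $j$ sites have $f_t\ge2e^v$. So at least $j/2$ sites have $f_t^{\rm near}\ge e^v$.

In case (b) this is impossible, since $f_t^{\rm near}$ is supported by at most $D<j/2$ sites. In case (a) we have $j/2>CD^2n$, so Claim 2 gives $v\le U-bs+\log D$. Using Claim 1,
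\[
\log\big(j^bf_T^*(j)\big)\le b(r+4\eta+s)+U-bs+\log D+2\le br+h_{f_T}(r)+(4b+3)\eta .
\]
This proves \eqref{goal}.
\end{proof}

\section{The cost of delocalization}

To spread the endpoint over $N$ sites, we favor the paths along a branching tree with $N$ leaves. When $d\ge2$ the tree has total length $O(N)$, and we can pay a constant cost per unit length. When $d=1$ its length is of order $N\log N$, so its long branches must be made cheaper. The first lemma does this, using a strip perturbation in the spirit of Newman and Piza \cite{NP}. Set
\[
\eps_m=Cm^{-1/9}\ \text{ if }d=1,\qquad\eps_m=C\ \text{ if }d\ge2,
\]
with $C$ large enough.

\begin{lemma}\label{block}
For every large integer $m$ there are integers $T\in[m^{10},Cm^{10}]$ and $x_0\in[1,Cm^{11}]$ such that, with $\Gamma=\exp(pT+T^{4/5})$ and $\gamma=\eps_mx_0$,
\[
\bP\big(Z_T^\circ(0,x_0\sigma)\ge e\,\Gamma\big)\ge e^{-\gamma}\qquad\text{for all }\sigma\in\{0,1\}^d .
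\]
\end{lemma}

\begin{proof}
Write $\Bl(t,x,g,\gamma)$ for the statement $\bP(Z_t(x)\ge e^{pt+g})\ge e^{-\gamma}$. It is symmetric in $x$. By concatenation, two such statements imply the one obtained by adding their parameters. By \eqref{jensen} there is $C_0$ such that $\Bl(1,\sigma,1,C_0)$ holds for $|\sigma|\le1$.

It suffices to prove $\Bl(T,x_0\sigma,T^{4/5}+2,\gamma-1)$. Indeed $\gamma\ll R$, so the paths leaving $\Box(0,2R)$ can be discarded as in Proposition \ref{quant}. For $d\ge2$, take $T=x_0=m^{10}$ and concatenate unit blocks.

Let $d=1$. The variable $\log Z_k(k)$ dominates a sum of $k$ independent copies of the integrable variable $\log Z_1(1)$. After increasing $C_0$, Markov's inequality gives $\Bl(k,k,-C_0k,1)$ for all integers $k\ge0$.

Put $\theta=m^{-1/8}$ and $w=m^{1/4}$. By \eqref{maxmom},
\[
\int_{\mathbb R}\theta e^{\theta g}\,\bP(Z_m\ge e^{pm+g})\,dg\ge m^{-C}.
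\]
The range $|g|>Cm$ contributes a negligible amount, because $\bE Z_m=1$. So for some $|g|\le Cm$ the event $E=\{Z_m\ge e^{pm+g}\}$ satisfies $\bP(E)\ge m^{-C}e^{-\theta g}$. In particular $g\ge-Cm^{1/8}\log m$. Let $\ell=\int_0^m\mu_m(|\omega(s)|\le w)\,ds$. We distinguish two cases. In both, all relevant probabilities and weights exceed $e^{-Cm}$, so by \eqref{jumps} we may ignore the paths with more than $m^2$ jumps.

\begin{itemize}
\item Suppose $\bP(E,\ \ell\ge m/2)\ge\bP(E)/2$. Add the drift $2w/(\beta m)$ to $B_x$ for $|x|\le w$, during $[0,m]$. Its squared norm is at most $Cw^3/m\le1$. By Jensen's inequality it raises $\log Z_m$ by at least $w$ on $\{\ell\ge m/2\}$. By (G2) and the pigeonhole principle, $\Bl(m,x,g+w-C\log m,\,2\theta g+C\log m)$ holds for some $0\le x\le m^2$.

\item Otherwise $\int_0^m\bE[\one_E\,\mu_m(|\omega(s)|>w)]\,ds\ge m\bP(E)/4$. For some $s$, the event $E\cap\{\mu_m(|\omega(s)|>w)\ge1/8\}$ then has probability at least $\bP(E)/8$. By the pigeonhole principle there are $x,y$, with $|y|>w$, such that the paths through $(s,y)$ and $(m,x)$ have weight at least $m^{-C}e^{pm+g}$ with probability at least $m^{-C}\bP(E)$. This weight is a product of two independent factors, whose laws are invariant under reflection of their displacements. So we may assume $w<y\le x\le3m^2$, and $\Bl(m,x,g-C\log m,\,\theta g+C\log m)$ holds.
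\end{itemize}

In both cases we have $\Bl(m,x,g',\gamma')$ with $0\le x\le3m^2$, $|g'|\le Cm$, $\gamma'=2\theta g_++C\log m$, and
\[
x+g'_+\ge g_++w/2,\qquad g'_-\le Cm^{1/8}\log m .
\]
Append $\Bl(k,k,-C_0k,1)$ with $k=\lfloor g'_+/C_0\rfloor$, and then $\lceil g'_-\rceil+1$ copies of $\Bl(1,0,1,C_0)$. We obtain $\Bl(m_1,x_1,1,\gamma_1)$, where
\[
m\le m_1\le Cm,\qquad c(g_++w)\le x_1\le Cm^2,\qquad\gamma_1\le C(\theta g_++m^{1/8}\log m)\le m^{-1/9}x_1 .
\]
Finally, concatenate $2m^9$ copies of this block, in the same direction if $\sigma=1$ and in alternating directions if $\sigma=0$. This gives the result with $T=2m^9m_1$ and $x_0=2m^9x_1$.
\end{proof}

Fix an even integer $J$ with $J^{1/9}>4^{d+1}$, and let $K=J^{100}/4$. Constants may now depend on $J$. Call a function $Y:\Z^d\to[0,1]$ \emph{$(m,n)$-good} if
\begin{itemize}
\item $\sum_xY(x)^\theta\le n$, where $\theta=m^{-5}$;
\item $Y\ge e^{-m^{40}}$ at $n$ marked sites, whose mutual distances are at least $m^{100}$.
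\end{itemize}
The next lemma builds one generation of the tree.

\begin{lemma}\label{stage}
For every large multiple $m$ of $J$ there are $\tau_m\in[m^{98},m^{111}]$ and $\lambda_m\ge\exp(p\tau_m+\tau_m^{9/10})$ with the following property. If $Y$ is $(m,n)$-good, then with probability at least $\exp(-Cnm^{100}\eps_m)$ the function $Y_{\tau_m}/\lambda_m$ is $(m/J,\,nK^d/4)$-good, and each new marked site is within distance $m^{100}$ of an old one.
\end{lemma}

\begin{proof}
Take $T,x_0,\Gamma,\gamma$ from Lemma \ref{block}. Let $\theta=m^{-5}$, $k_*=\lfloor m^{100}/(2x_0)\rfloor\ge cm^{89}$ and $W_k=\Gamma^{-k}Y_{kT}$. To each marked site $z$ and each $a\in\{0,\dots,K-1\}^d$ we attach a moving \emph{target}
\[
z_a(k)=z+20Ra+x_0\lfloor ka/K\rfloor,\qquad0\le k\le k_*,
\]
where integer parts are taken coordinatewise. Its steps lie in $x_0\{0,1\}^d$. Two targets with the same $z$ are at distance at least $20R+x_0\lfloor k/K\rfloor$. Two targets with different $z$ are at distance at least $m^{100}/3$. In particular, at step $k_*$ all mutual distances are at least $(m/J)^{100}$.

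We define a law $\bQ$ step by step. At step $k\ge1$, a target is \emph{active} if $W_k<1$ on $\Box(z_a(k),5R)$. No target is active at step $0$. Given $\G_{kT}$, condition the increments on $[kT,(k+1)T]$ to satisfy
\[
Z_T^\circ(z_a(k),z_a(k+1))\ge e\,\Gamma\quad\text{for every active target}.
\]
These events are increasing, and they depend on the disjoint \emph{active boxes} $\Box(z_a(k),2R)$. Thus
\begin{equation}\label{dens}
d\bQ/d\bP\le\exp(\gamma k_*nK^d)\le\exp(Cnm^{100}\eps_m).
\end{equation}

\claim1 with $\bQ$-probability at least $3/4$, at least half of the targets satisfy $W_{k_*}(z_a(k_*))\ge e^{-m^{30}}$.

By \eqref{jensen}, $\bP(Z_T(y)<\Gamma e^{-m^{30}})\le e^{-m}$ for $|y|\le m^{21}$. By (G3), the same bound holds at each step under $\bQ$, given the past. Let $X_k=\log W_k(z_a(k))$. Using the paths from $z$, we get $X_1\ge-m^{40}-m^{30}$, except with probability $e^{-m}$. If the target is inactive at a step $k\ge1$, use the paths from a site of $\Box(z_a(k),5R)$ where $W_k\ge1$. They give $X_{k+1}\ge-m^{30}$, except with probability $e^{-m}$. If the target is active, then $X_{k+1}\ge X_k+1$. Since $k_*>m^{40}+1$, we have $X_{k_*}\ge-m^{30}$ except with probability $k_*e^{-m}\le1/8$. Markov's inequality proves the claim.

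\claim2 with $\bQ$-probability at least $3/4$, $\sum W_{k_*}^\theta\le ne^{m^7}$.

Fix $k$ and condition on $\G_{kT}$. Split the partition function of this step as $Z'(x,y)+Z''(x,y)$, where $Z'$ collects the paths that avoid all active boxes. The law of $Z'$ is not affected by the conditioning. By \eqref{sandwich}, \eqref{psi} and \eqref{tail},
\[
\sum_y\bE_\bQ(Z'(x,y)/\Gamma)^\theta\le De^{\theta^2\beta^2T/2-\theta T^{4/5}}+\Gamma^{-\theta}e^{-\theta R/2}\le1/4 .
\]
A path with $\nu$ jumps meets at most $1+\nu/(16R)$ active boxes, and each box contributes a density at most $e^\gamma$. So $\bE_\bQ M_T^\omega\le e^{\gamma+\nu}$. Let $\rho_x$ be the distance from $x$ to the active boxes. By \eqref{jumps} and Jensen's inequality,
\[
\sum_y\bE_\bQ(Z''(x,y)/\Gamma)^\theta\le\sum_ye^{\theta(\gamma+CT-\max(|y-x|,\rho_x))}\le e^{Cm^6-\theta\rho_x/2}.
\]
This is at most $1/4$ if $\rho_x>3R$. There are at most $CR^dn$ other sites $x$, and $W_k(x)<1$ at each of them, by the definition of active targets. Subadditivity of $u\mapsto u^\theta$ now gives
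\[
\bE_\bQ\sum W_{k+1}^\theta\le\tfrac12\bE_\bQ\sum W_k^\theta+ne^{Cm^6}.
\]
Since $\sum W_0^\theta\le n$, the claim follows.

\medskip
By \eqref{dens}, the conclusions of both claims hold with $\bP$-probability at least $\exp(-Cnm^{100}\eps_m)$. On this event $W=e^{-2m^{12}}W_{k_*}$ satisfies $\sum W^\theta\le ne^{-m^7}$, and $W\ge e^{-2m^{30}}$ at $n_1=nK^d/2$ targets. We use one more unit of time to remove the high peaks. Condition on $\G_{k_*T}$, and let $W'$ be the evolution of $W$ during this unit of time.

\claim3 there is a constant $C_2\ge1$ such that $\bP(\max W'\le2C_2,\ \sum W'^\theta\le n)\ge e^{-5n}$.

Let $q(x)=\max_z(\log W(z)-|x-z|)_+$, and give $B_x$ the drift $u_x=-q(x)/\beta$. Then
\[
\|u\|^2\le C\sum_{z:\,W(z)>1}(1+\log W(z))^{d+2}\le C\theta^{-d-2}\sum W^\theta\le n .
\]
Along a path from $x$ with $\nu$ jumps we have $q\ge\log_+W(x)-\nu$. By \eqref{jumps},
\[
\bE^uW'(y)\le\alpha(y):=C\sum_x\min(1,W(x))\,e^{-|x-y|}.
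\]
Here $\alpha\le C_2$, $\sum\alpha\le n$ and $\sum\alpha^\theta\le C\theta^{-d}\sum W^\theta\le n/2$. By Markov's inequality and (G3), the event of the claim has $\bP^u$-probability at least $\frac12\prod_y(1-\alpha(y)/(2C_2))\ge\frac12e^{-n}$. The claim follows from (G2).

\medskip
The probability that $B_z$ decreases by more than $m$ over this unit of time, at half or more of the $n_1$ targets $z$, is at most $2^{n_1}e^{-m^2n_1/4}\le\frac12e^{-5n}$. So, by \eqref{stay} and Claim 3, with probability at least $\frac12e^{-5n}$ the function $W'/(2C_2)$ is $(m/J,\,nK^d/4)$-good. The lemma holds with $\tau_m=k_*T+1$ and $\lambda_m=2C_2e^{2m^{12}}\Gamma^{k_*}$.
\end{proof}

\begin{proposition}\label{flat}
There is $C_3\ge1$ such that, for every large power $N$ of $K^d/4$, there is a time $\tau\in[N^c,N^C]$ with the following property. If a probability $f$ on $\Z^d$ satisfies $\max f\ge1/N$ and
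\begin{equation}\label{regular}
\bP\Big(\sum f_\tau\le e^{p\tau+\tau^{3/4}}\Big)\ge1/2,
\end{equation}
then $\bP\big(\max f_\tau\le\frac{C_3}{N}\sum f_\tau\big)\ge e^{-C_3N}$.
\end{proposition}

\begin{proof}
Fix $i_0$ such that Lemma \ref{stage} applies to $J^i$ for all $i>i_0$. Write $N=(K^d/4)^{i_1-i_0}$, and put
\[
m=J^{i_1},\qquad\tau=\sum_{i_0<i\le i_1}\tau_{J^i},\qquad\rho=N\tau^2.
\]
We may assume $f(0)=\max f$. Let $f'=f\one_{\Box(0,3\rho)}$. Since $N$ and $\rho$ are bounded by powers of $m$, the function $e^{-m^6}f'$ is $(m,1)$-good, with marked site $0$.

Apply Lemma \ref{stage} successively at the scales $J^i$, for $i=i_1,\dots,i_0+1$, with $n_i=N(K^d/4)^{i_0-i}$ marked sites. In every dimension $m^{100}\eps_m\le Cm^{100d-1/9}$, so the total cost is
\[
C\sum_in_iJ^{100i}\eps_{J^i}\le CN\sum_i\big(4^{d+1}J^{-1/9}\big)^i\le CN .
\]
Hence there is a deterministic $\lambda\ge e^{p\tau+\tau^{9/10}}$ such that, with probability at least $e^{-CN}$,
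\[
\max f'_\tau\le\lambda\qquad\text{and}\qquad\sum_{|y|\le\rho}f'_\tau(y)\ge2cN\lambda ,
\]
where $c\le1$.

It remains to put back $f-f'$. With weights computed from the initial condition $f$, consider the events
\begin{align*}
A_1&=\{\max f'_\tau\le\lambda\},\\
A_2&=\{\text{the paths staying in }\Box(0,2\rho)\text{ have weight at least }cN\lambda\},\\
A_3&=\{\text{the paths avoiding }\Box(0,2\rho)\text{ have weight at most }\lambda\},\\
A_4&=\{\text{the paths with at least }\rho\text{ jumps have weight at most }c\lambda\}.
\end{align*}
By \eqref{jumps}, $\bP(A_4^c)\le e^{-\rho/2}$. So $\bP(A_1\cap A_2)\ge e^{-CN}-e^{-\rho/2}$. By \eqref{regular}, $\bP(A_3)\ge1/2$. The environment in $\Box(0,2\rho)$ determines $A_2$ and is independent of $A_3$. Given this part of the environment, $A_1$ and $A_3$ are decreasing events. By (G3), $\bP(A_1\cap A_2\cap A_3)\ge\frac12\bP(A_1\cap A_2)$. Since $\rho/N\to\infty$, all four events occur together with probability at least $\frac14e^{-CN}$. When they do, $\max f_\tau\le3\lambda$ and $\sum f_\tau\ge cN\lambda$.
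\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{ranked}]
Let $T_0$ be a large perfect square, and put $T_k=4^kT_0$, $\eta_k=T_k^{4/5}$ and $\delta_k=T_k^{-1/20}$. Starting from $t_0=t$, $b_0=b_-$ and $r_0=\log N$, define
\[
t_{k+1}=t_k-T_k,\qquad b_{k+1}=b_k+2\delta_k,\qquad r_{k+1}=r_k+3\eta_k+g_{b_k+\delta_k},
\]
where the last term is computed with $T=T_k$. If $T_0$ is large, then $b_k\le b_+$ and $C_1\eta_{k+1}\le T_k^{5/6}$ for all $k$. Stop at the first index $\bar k$ with $t_{\bar k}\le T_{\bar k}$.

Let $q_k$ be the probability that $Z_{t_k}(\cdot)$ is not $(r_k,b_k,C_1\eta_k)$-steep. Case (b) of Proposition \ref{step} gives $q_{\bar k}\le2\exp(-Ne^{\eta_{\bar k}})$. Case (a), applied conditionally on $\G_{t_{k+1}}$, gives $q_k\le q_{k+1}+2\exp(-Ne^{\eta_k})$ for $k<\bar k$. Therefore
\[
q_0\le\sum_{k\ge0}2\exp(-Ne^{\eta_k})\le e^{-N}.
\]
This is the theorem, with $b=b_-$ and $C=e^{C_1\eta_0}$.
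\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On the event of Theorem \ref{ranked},
\[
1=\sum_j\mu_t^*(j)\le NV_t+CV_t\sum_{j>N}(N/j)^b\le C'NV_t .
\]
This gives the upper bound in (i). By \eqref{rate}, $f=\one_{\{0\}}$ satisfies \eqref{regular} when $N$ is large. The admissible $N$ form a geometric sequence, so Proposition \ref{flat} gives the lower bound in (i). We prove (ii) in three steps.

\claim1 $\liminf V_t\log t\ge c$ a.s.

Let $s_k=\sqrt k$. By (i) and the Borel--Cantelli lemma, $V_{s_k}\ge c/\log k$ for all large $k$. Let $x$ be a favorite site at time $s_k$. For $s\in[s_k,s_{k+1}]$, \eqref{stay} gives
\[
\log(V_s/V_{s_k})\ge\beta(B_x(s)-B_x(s_k))-C(s-s_k)-\log(Z_s/Z_{s_k}).
\]
By It\^o's formula, $\log(Z_s/Z_{s_k})$ is bounded above by a continuous martingale started at $0$ with bracket at most $\beta^2(s-s_k)$. So the probability that $V_s<V_{s_k}/e$ somewhere in this interval is at most $Ce^{-c\sqrt k}$. This is summable, and the claim follows.

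\claim2 $\liminf V_t\log t\le C$ a.s.

Take $N$ and $\tau$ as in Proposition \ref{flat}, and let $n=\lceil e^{2C_3N}\rceil$. For $0\le k<n$ put
\[
X_k=\log(Z_{(k+1)\tau}/Z_{k\tau})-p\tau.
\]
Then $\sum_k\bE X_k=\bE\log Z_{n\tau}-pn\tau\le0$. Given $\G_{k\tau}$, the ratio $Z_{(k+1)\tau}/Z_{k\tau}$ is a convex combination of copies of $Z_\tau$. The function $u\mapsto(\log u-p\tau)_-$ is convex, so $\bE(X_k)_-\le C\sqrt\tau\log\tau$ by \eqref{rate}. It follows that $\sum_k\bE(X_k)_+\le Cn\sqrt\tau\log\tau$.

Call $k$ regular if $f=\mu_{k\tau}(\cdot)$ satisfies \eqref{regular}. This is a $\G_{k\tau}$-measurable event. The expected number of other indices is at most
\[
2\sum_k\bP(X_k>\tau^{3/4})\le Cn\tau^{-1/4}\log\tau=o(n).
\]
So at least $n/2$ indices are regular, with probability tending to $1$ as $N\to\infty$. By Proposition \ref{flat}, applied at the successive regular indices, the probability that this happens while $V_{k\tau}>C_3/N$ for all $k\le n$ is at most $(1-e^{-C_3N})^{n/2}$. This tends to $0$.

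Hence, almost surely, for infinitely many $N$ there is $t\le n\tau\le e^{CN}$ with $V_t\le C_3/N$. These times tend to infinity because $V$ is continuous and positive. They satisfy $V_t\log t\le CC_3$.

\claim3 $\limsup V_t=1$ a.s.

Let $0<\eps<1$, and let $f$ be a probability with $f(x)\ge\eps$. Give $B_x$ the drift $a/\beta$ during one unit of time. By \eqref{stay}, $f_1(x)\ge\eps e^{a-C}$ with probability at least $3/4$ under the drifted law. Let $\sigma\in(0,1]$ be the length of the final time interval in $[0,1]$ without a jump. Then $\sum_{y\ne x}f_1(y)$ has drifted mean at most $e^a\,\E e^{-a\sigma}$, which is $o(e^a)$ as $a\to\infty$. Taking $a$ large and using (G2), we obtain
\[
\bP(V_{n+1}\ge1-\eps\mid\G_n)\ge c(\eps)>0\quad\text{on }\{V_n\ge\eps\}.
\]
By the conditional Borel--Cantelli lemma and (i),
\[
\bP(\limsup V_t\ge1-\eps)\ge\bP(V_n\ge\eps\text{ for infinitely many }n)\ge1-Ce^{-c/\eps}.
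\]
Letting $\eps\to0$ ends the proof.
\end{proof}

\section*{Appendix}

For a deterministic drift $u=(u_x(s))$, put $\|u\|^2=\sum_x\int u_x(s)^2ds$ and let $\bP^u$ be the law of $(B_x+\int_0^\cdot u_x)_x$. Let $\mathcal F_n$ be generated by the increments of $B_x$, $|x|\le n$, over the $2^n$ dyadic subintervals of $[0,t]$.

\medskip\noindent
\textbf{(G1)} \emph{Let $F$ be $\log Z_t$ or $\log f_t^*(j)$, with $t>0$ and $f\neq0$. Then $\bE e^{\theta(F-\bE F)}\le e^{\theta^2\beta^2t/2}$ for all real $\theta$. In particular $\bP(|F-\bE F|>\beta\sqrt{2tn})\le2e^{-n}$.}

A drift $u$ changes each $H_t(\omega)$ by at most $\sqrt t\,\|u\|$, so it changes $F$ by at most $\beta\sqrt t\,\|u\|$. The statement is then the Gaussian concentration inequality \cite{L}.

\medskip\noindent
\textbf{(G2)} \emph{For every event $A$, $\bP(A)\ge\bP^u(A)^2e^{-\|u\|^2}$.}

This is the Cauchy--Schwarz inequality, since the Cameron--Martin density has second moment $e^{\|u\|^2}$.

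\medskip\noindent
\textbf{(G3)} \emph{Call an event of $\G_t$ increasing if it is preserved by adding nonnegative drifts, and decreasing if its complement is increasing. Two increasing events, or two decreasing events, are positively correlated under $\bP$ and under $\bP^u$.}

Their conditional probabilities given $\mathcal F_n$ are monotone functions of finitely many independent variables. Apply Harris' inequality and let $n\to\infty$.

\medskip\noindent
\textbf{(G4)} \emph{The function $\theta\mapsto\theta^{-1}\log\bE Z_t^\theta$ is convex on $(0,1]$.}

By a theorem of Chen \cite[Theorem 1]{Ch}, $\theta^{-1}\log\bE e^{\theta F}$ is convex in $\theta$ whenever $F$ is a convex function of a finite dimensional standard Gaussian vector and has all positive exponential moments. This applies to $F=\log\bE[Z_t\mid\mathcal F_n]$, which is the logarithm of a mixture of exponentials of affine functions. It remains to let $n\to\infty$, using $\bE[Z_t\mid\mathcal F_n]\to Z_t$ in $L^1$.

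\end{document}
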